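\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\sE}{\mathsf E}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Orb}{Or}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sdet}{Sdet}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Absence of a phase transition for nearest neighbour\\ spatial random permutations in two dimensions}
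\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nearest neighbour spatial random permutations on $\Z^2$, also known as the monomer double-dimer model, in which every jump costs an energy $\alpha$. Our first result is that cycle lengths have exponential tails for every $\alpha\in\R$, uniformly in the domain. The Kosterlitz--Thouless transition that has been conjectured for this model therefore does not occur. We also show, for every $\alpha$, that a self-avoiding walk forced through the system is never space filling, that correlations decay exponentially, and that the free energy is analytic. The first result extends to the double-dimer model with an arbitrarily weak attraction between its two layers, and to the nearest neighbour resonating valence bond state. The proofs rest on a representation of the permutations as a positive mixture of frustrated $SU(2)$ spin systems.
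\end{abstract}

\section{Introduction}

A nearest neighbour spatial random permutation of a finite subset of $\Z^d$ is a bijection $\pi$ that moves each site by at most one step, chosen with probability proportional to
\begin{equation}\label{eq:original}
\exp\big(-\alpha\,\#\{x:\pi(x)\neq x\}\big),\qquad \alpha\in\R .
\end{equation}
Its cycles form a gas of mutually avoiding oriented polygons. The central problem, which originates in the theory of the Bose gas \cite{BU}, is whether these polygons become long as $\alpha$ decreases. On a bipartite graph the model is the monomer double-dimer model with monomer activity $e^{\alpha}$, and the limit $\alpha\to-\infty$ is the double-dimer model.

Betz and Taggi \cite{BT} proved that cycle lengths have exponential tails when $\alpha+\frac12\log(1+e^{-2\alpha})$ exceeds the logarithm of the connective constant. On $\Z^2$ this corresponds to a threshold of about $0.89$. For $d\geq3$, Quitmann and Taggi \cite{QT}, building on \cite{T}, established long-range order of the two-point function at sufficiently negative $\alpha$; see \cite{KTW} for longer jumps. For $d=2$, Taggi and Wu \cite{TW} proved that on a torus of side $L$ the expected fraction of sites in the cycle of the origin is $O(1/\sqrt{\log L})$. To our knowledge this is the best available bound that holds for all $\alpha$. Both \cite{BT} and \cite{TW} state the expectation that the planar model has a Kosterlitz--Thouless transition, with polynomial decay below a finite value of $\alpha$. This is supported by simulations of a variant with Gaussian jumps \cite{Betz}, and by the conformal invariance of the loops at $\alpha=-\infty$ \cite{Kenyon}.

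We prove that this transition does not exist. On $\Z^2$, cycle lengths have exponential tails for every real $\alpha$, correlations decay exponentially, and the free energy is analytic. We also settle, in two dimensions, the question raised in \cite{BT} of whether a self-avoiding walk surrounded by the cycles can fill space, as a single supercritical walk does \cite{DKY}. It cannot: its length is at most proportional to the distance between its endpoints.

These results agree with predictions in the physics literature. Using renormalisation group arguments and simulations, Desai, Pujari and Damle \cite{DPD} predicted that, in the absence of further interactions, any positive fugacity of interlayer dimers destroys the critical state of a bilayer dimer model. Their model is then \eqref{eq:original}. Wilkins and Powell \cite{WP} predicted that an infinitesimal attraction synchronises the two layers of the double-dimer model. Our first theorem covers this model too. It also gives exponential decay of spin correlations in the nearest neighbour resonating valence bond state on the square lattice. This has long been observed numerically \cite{LDA,TSH}, and we know of no earlier proof.

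The main idea is to expose a non-abelian symmetry. A cycle has two orientations, and the resulting factor $2$ is the trace of the identity of $SU(2)$. Kenyon \cite{Kenyon} used this to study double dimers through Kasteleyn matrices with entries in $SL_2$. The symmetry alone cannot force short cycles, since the double-dimer model has it as well. We combine it with three observations. First, the determinant of a matrix of quaternions is non-negative. Second, averaging a Kasteleyn matrix over independent random elements of $SU(2)$ rewards cycles of length two relative to longer ones. Third, a pair of adjacent fixed points can be traded for a cycle of length two, and by the Heilmann--Lieb bound \cite{HL} a small amount of such trading leaves all weights non-negative. Together these show that for each finite $\alpha$ the permutations are described by a \emph{positive} mixture of classical $SU(2)$ spin systems at a \emph{positive} temperature. This temperature tends to zero as $\alpha\to-\infty$.

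The problem is thereby related to Polyakov's prediction \cite{Polyakov} that planar non-abelian spin systems are disordered at all temperatures. For the ferromagnetic $O(N)$ models this was recently proved by OpenAI \cite{OAI} and by Ding, Huang and Yang \cite{DHY}; see \cite{Oshikawa} for the $\R P^2$ model. The spin systems that arise here have arbitrary, frustrated couplings, and we need to control all boundary conditions. We therefore prove the required estimate in full. Its mechanism, the lowering of the stiffness by non-commuting spin waves, goes back to \cite{Polyakov} and also underlies \cite{OAI}, and we claim no credit for it.

Section \ref{s:results} contains the definitions and the statements. The representation is derived in Section \ref{s:rep} and the estimate on spin systems in Section \ref{s:spin}. Sections \ref{s:cycles}, \ref{s:walk} and \ref{s:mixing} contain the proofs of the three theorems.

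\section{Definitions and main results}\label{s:results}

Let $G=(V,E)$ be a finite simple graph, and let $\mathcal S_V$ be the set of bijections $\pi$ of $V$ such that each $\pi(x)$ equals $x$ or is adjacent to $x$. Objects indexed by a subset $U\subset V$ refer to the induced subgraph. We write $\gamma_z$ for the cycle containing $z$, $|\gamma_z|$ for its number of vertices, and $\Orb(A)$ for the union of the cycles meeting $A$. A cycle is called \emph{proper} if it has at least three vertices.

It costs little to work with three parameters $\rho,t,\theta\geq0$. If $\pi$ has $n_1$ fixed points, $n_2$ transpositions and $n_3$ proper cycles, we set
\begin{equation}\label{eq:model}
W(\pi)=\rho^{n_1}t^{n_2}\theta^{n_3},\qquad Z(V)=\sum_{\pi\in\mathcal S_V}W(\pi),\qquad \bbP_V(\pi)=\frac{W(\pi)}{Z(V)},
\end{equation}
with $0^0=1$ and $Z(\emptyset)=1$. The model \eqref{eq:original} is the case $\rho=e^\alpha$, $t=\theta=1$. Since $W$ is a product over cycles, the spatial Markov property holds: given the cycles meeting $A$, the remaining permutation has law $\bbP_{V\setminus\Orb(A)}$. We assume throughout that
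\begin{equation}\label{eq:ass}
\theta\geq1,\qquad t+\rho^2/16>1 .
\end{equation}
In particular, \eqref{eq:original} satisfies \eqref{eq:ass} for every $\alpha\in\R$. Constants $C,c>0$ may change from line to line and depend only on $(\rho,t,\theta)$, unless indicated otherwise.

\begin{theorem}\label{t:cycles}
Assume \eqref{eq:ass}. There are $C,c>0$ such that for every finite subgraph $(V,E)$ of $\Z^2$ with $Z(V)>0$, every $z\in V$ and every $\ell\in\mathbb N$,
\[
\bbP_V(|\gamma_z|>\ell)\leq Ce^{-c\ell}.
\]
\end{theorem}

Thus on $\Z^2$ the threshold $\alpha_0$ of \cite[Theorem 2.1]{BT} can be replaced by $-\infty$. The subgraph need not be induced, so the hexagonal lattice is included. The lattice permutations of \cite{T} correspond to $t=\theta=N/2$, and the theorem covers all $N\geq2$ and $\rho\geq0$ except $(N,\rho)=(2,0)$. This exception is the double-dimer model, for which the conclusion is false \cite{Kenyon}. The attractive double-dimer model is the case $\rho=0$, $\theta=1$, $t>1$.

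For another application, colour the vertices black and white according to parity and place a quantum spin $\frac12$ at each of them. The nearest neighbour resonating valence bond state is the sum, over all perfect matchings $D$, of $\bigotimes_{\{b,w\}\in D}(\uparrow_b\downarrow_w-\downarrow_b\uparrow_w)$, where $b$ is black. By the loop formula of \cite{Sutherland,LDA}, its spin correlations satisfy $|\langle\mathbf S_x\cdot\mathbf S_y\rangle|=\frac34\bbP_V(y\in\gamma_x)$ with $(\rho,t,\theta)=(0,2,2)$. Theorem \ref{t:cycles} therefore gives the following.

\begin{corollary}
There are $C,c>0$ such that, on every finite subgraph of $\Z^2$ with a perfect matching, the nearest neighbour resonating valence bond state satisfies $|\langle\mathbf S_x\cdot\mathbf S_y\rangle|\leq Ce^{-c|x-y|}$.
\end{corollary}

Our second result concerns a walk forced through the system. Let $\rho>0$. By a \emph{path} we mean a directed self-avoiding path with at least one vertex. For a path $\gamma$ and $a,z\in V$, put
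\[
q_V(\gamma)=\frac{Z(V\setminus\gamma)}{Z(V)},\qquad Z^{a\to z}(V)=\sum_{\gamma:a\to z}Z(V\setminus\gamma),\qquad \bbP_V^{a\to z}(\gamma)=\frac{Z(V\setminus\gamma)}{Z^{a\to z}(V)} .
\]
For $t=\theta=1$, the last expression is the law of the embedded walk of \cite{BT}, and $Z^{a\to z}(V)/Z(V)$ is the two-point function of \cite{TW}. Let $\mathcal G_n$ be the class of finite graphs in which every ball of radius $n$ induces a graph isomorphic to a subgraph of $\Z^2$. It contains all finite subgraphs of $\Z^2$, as well as tori and cylinders of circumference at least $2n+2$.

\begin{theorem}\label{t:walk}
Assume \eqref{eq:ass} and $\rho>0$. There are $n_0,C,c>0$ such that for all $(V,E)\in\mathcal G_{n_0}$, $a\in V$ and $n\in\mathbb N$,
\begin{equation}\label{eq:walk}
\sum_{\gamma\text{ starts at }a,\ |\gamma|\geq n}q_V(\gamma)\leq Ce^{-cn}.
\end{equation}
Consequently, Theorem \ref{t:cycles} holds on $\mathcal G_{n_0}$, and if $z$ is at finite graph distance $k$ from $a$, then
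\begin{equation}\label{eq:twopoint}
\frac{Z^{a\to z}(V)}{Z(V)}\leq Ce^{-ck},\qquad \bbP_V^{a\to z}(|\gamma|\geq n)\leq Ce^{Ck-cn}.
\end{equation}
\end{theorem}

Finally, the model \eqref{eq:original} has no phase transition of any other kind. We call a function $\mathcal F_B$-measurable if it depends only on $\pi(x)$ and $\pi^{-1}(x)$ for $x\in B$, and we write $\Lambda_n=\{-n,\dots,n\}^2$.

\begin{theorem}\label{t:mixing}
Let $t=\theta=1$ and $\rho=e^\alpha$ with $\alpha\in\R$. Let $V\subset\Z^2$ be finite and $B,B'\subset V$. Let $f$ be $\mathcal F_B$-measurable and $f'$ be $\mathcal F_{B'}$-measurable, both bounded by $1$ in absolute value.
\begin{itemize}
\item[(i)] If $B\subset U\subset V$, then $|\bbE_Vf-\bbE_Uf|\leq C\sum_{x\in B}\sum_{y\in V\setminus U}e^{-c|x-y|}$. In particular, $\bbP_V$ converges as $V\uparrow\Z^2$, and the limit does not depend on the exhaustion.
\item[(ii)] $|\Cov_V(f,f')|\leq C(|B|+|B'|)e^{-c\dist(B,B')}$.
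\item[(iii)] The free energy $\lim_n|\Lambda_n|^{-1}\log Z(\Lambda_n)$ is a real analytic function of $\alpha\in\R$.
\end{itemize}
\end{theorem}

\section{A positive representation}\label{s:rep}

In this section $G$ is any finite simple planar bipartite graph of maximal degree at most $4$, and $\theta=1$. Edges are written $e=\{b,w\}$ with $b$ black. We set
\[
\eps=\rho^2/16,\qquad r=\sqrt{t+\eps}>1,\qquad \sigma_e(\pi)=\one\{\pi(b)=w\}-\one\{\pi(w)=b\}.
\]
Thus $\sigma_e\neq0$ exactly when $e$ lies on a proper cycle. A permutation is the same as a triple $(M,D_1,D_2)$, where $M$ is the set of fixed points and $D_1,D_2$ are perfect matchings of $V\setminus M$. They record the jumps out of the black and the white vertices, respectively. In these terms $W=\rho^{|M|}t^{|D_1\cap D_2|}$ and $\sigma=\one_{D_1}-\one_{D_2}$.

Let $\mathbb H$ be the quaternions, with imaginary units $\qi,\qj,\qk$ and scalar product $\langle v,v'\rangle=\re(v\bar v')$. The unit sphere $\bbS\subset\mathbb H$ is the group $SU(2)$, and all integrals over it are taken with respect to normalised Haar measure. We identify $\mathbb C$ with $\R+\R\qi$, and the quaternion $\xi+\xi'\qj$, where $\xi,\xi'\in\mathbb C$, with the matrix
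\[
\begin{pmatrix}\xi&\xi'\\-\bar\xi'&\bar\xi\end{pmatrix}.
\]
For an $n\times n$ matrix of quaternions, $\Sdet$ denotes the determinant of the corresponding complex $2n\times2n$ matrix. We use two classical facts.
\begin{itemize}
\item $\Sdet$ is multiplicative, real and non-negative, and $\Sdet(v)=|v|^2$ for $n=1$ \cite{Aslaksen}.
\item A finite planar bipartite graph with colour classes of equal size admits signs $k_e=\pm1$ with the following property \cite{Kasteleyn}. If $K(\xi)$ is the black-by-white matrix with entries $k_e\xi_e$ on edges and $0$ elsewhere, then $\det K(\xi)=\pm\sum_D\prod_{e\in D}\xi_e$ identically in $\xi\in\mathbb C^E$, the sum being over perfect matchings.
\end{itemize}

The first step is to trade fixed points for transpositions. For $M\subset V$ define
\[
\mu(M)=\sum_{D}(-\eps)^{|D|}\rho^{|M|-2|D|},
\]
where $D$ runs over all matchings, perfect or not, of the graph induced by $M$. We write $V(D)$ for the set of vertices covered by $D$.

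\begin{lemma}\label{l:HL}
For all $M\subset V$ we have $\mu(M)\geq0$ and $\sum_D\eps^{|D|}\mu(M\setminus V(D))=\rho^{|M|}$, where $D$ runs over the matchings of $M$.
\end{lemma}

\begin{proof}
If $\rho=0$, then $\mu(M)=\one\{M=\emptyset\}$ and both claims are trivial. Let $\rho>0$. As in \cite{HL}, we show by induction on $|M|$ that $\mu(M)\geq\frac\rho2\mu(M\setminus\{x\})>0$ for $x\in M$. Indeed,
\[
\mu(M)=\rho\,\mu(M\setminus\{x\})-\eps\sum_{y\in M,\,y\sim x}\mu(M\setminus\{x,y\})\geq\Big(\rho-4\eps\cdot\frac2\rho\Big)\mu(M\setminus\{x\})=\frac\rho2\mu(M\setminus\{x\}).
\]
The sum in the second claim equals $\sum_{D'}\rho^{|M|-2|D'|}\sum_{D\subset D'}\eps^{|D|}(-\eps)^{|D'\setminus D|}$, and only $D'=\emptyset$ contributes.
\end{proof}

For $v\in\bbS^E$ and $\phi\in\bbS^V$, let $v^\phi_e=\phi_bv_e\phi_w^{-1}$.

\begin{proposition}\label{p:rep}
There is a continuous function $\Theta:\bbS^E\to[0,\infty)$, satisfying $\Theta(v^\phi)=\Theta(v)$ for all $v$ and $\phi$, with the following property. Let $p_e:\bbS\to\R$, $e\in E$, be continuous functions, and put
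\[
m_0(e)=\int p_e(v)\dd v,\qquad m_1(e)=r\int v\,p_e(v)\dd v,\qquad m_{-1}(e)=\overline{m_1(e)}.
\]
If $m_1(e)\in\mathbb C$ for all $e$, then
\begin{equation}\label{eq:rep}
\int\Theta(v)\prod_{e\in E}p_e(v_e)\dd v=\sum_{\pi\in\mathcal S_V}W(\pi)\prod_{e\in E}m_{\sigma_e(\pi)}(e).
\end{equation}
\end{proposition}

\begin{proof}
For each $M$ such that $V\setminus M$ has equally many black and white vertices, choose Kasteleyn signs for the graph induced by $V\setminus M$, and let $K^M$ be the associated matrix. The signs may depend on $M$ in an arbitrary way. Define
\[
\Theta(v)=\sum_M\mu(M)\Sdet K^M(rv),
\]
where the empty determinant is $1$. This is non-negative by Lemma \ref{l:HL}. Replacing $v$ by $v^\phi$ multiplies $K^M(rv)$ on both sides by diagonal matrices of unit quaternions, so $\Theta$ is invariant.

Fix $M$. Regard the complex determinant as a function of the $2\times2$ block $\xi$ associated with one edge $e$, the other blocks being arbitrary complex matrices. Each term of the Leibniz expansion contains at most two entries of $\xi$, and those containing $\xi_{11}\xi_{22}$ pair with those containing $\xi_{12}\xi_{21}$, with opposite signs. The determinant is therefore a linear combination of $1$, the entries of $\xi$, and $\det\xi$. For $\xi=rv_e$, the integrals of $1$, $\xi$ and $\det\xi$ against $p_e$ are
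\[
m_0(e),\qquad \operatorname{diag}\big(m_1(e),m_{-1}(e)\big),\qquad r^2m_0(e).
\]
The same three values are produced by a suitable complex measure on the matrices $\operatorname{diag}(\xi_e',\xi_e'')$ with $\xi_e',\xi_e''\in\{0,1\}$, since $1,\xi_e',\xi_e'',\xi_e'\xi_e''$ are linearly independent functions on this set. We may thus replace the integrals by these measures, one edge at a time. When all blocks are diagonal, the determinant factorises as
\[
\det K^M(\xi')\det K^M(\xi'')=\sum_{D_1,D_2}\prod_{e\in D_1}\xi_e'\prod_{e\in D_2}\xi_e''.
\]
Integrating and summing over $M$, we find that the left-hand side of \eqref{eq:rep} equals
\[
\sum_{(M,D_1,D_2)}\mu(M)\,(t+\eps)^{|D_1\cap D_2|}\prod_{e\in E}m_{\sigma_e}(e).
\]
Expand $(t+\eps)^{|D_1\cap D_2|}$ as a sum over the subset $D\subset D_1\cap D_2$ that receives the weight $\eps$. Remove $D$ from $D_1$ and $D_2$, and add $V(D)$ to $M$. This leaves $\sigma$ unchanged. For a given resulting triple $(M',D_1',D_2')$, the set $D$ ranges over all matchings of $M'$. By Lemma \ref{l:HL} the total coefficient of this triple is $\rho^{|M'|}t^{|D_1'\cap D_2'|}$, as required.
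\end{proof}

We now choose the functions $p_e$. The mean of $v$ under the probability density proportional to $e^{\beta\re v}$ is real. It depends continuously on $\beta$, vanishes at $\beta=0$ and tends to $1$ as $\beta\to\infty$. Since $r>1$, we can fix $\beta=\beta(\rho,t)<\infty$ for which this mean is $1/r$.

\begin{corollary}\label{c:rep}
Let $S\subset E$, $s\in\{\pm1\}^E$ and $\iota\in\{1,\qi\}$. For $v\in\bbS^E$, let $\sE_v$ be the expectation over $\phi\in\bbS^V$ with density proportional to $\exp\big(\beta\sum_{e\notin S}s_e\langle\phi_bv_e,\phi_w\rangle\big)$. Then
\[
\Big|\sum_{\pi:\,\sigma_e\neq0\ \forall e\in S}W(\pi)\prod_{e\in S}\iota^{\sigma_e}\prod_{e\in E}s_e^{\sigma_e}\Big|
\leq4^{|S|}\Big(\sum_{\pi:\,\sigma_e=0\ \forall e\in S}W(\pi)\Big)\sup_v\Big|\sE_v\prod_{e\in S}\langle\phi_bv_e\phi_w^{-1},\iota\rangle\Big|.
\]
\end{corollary}

\begin{proof}
For $e\notin S$, let $p_e$ be the probability density proportional to $e^{\beta s_e\re v}$, so that $m_0(e)=1$ and $m_1(e)=s_e$. For $e\in S$, let $p_e(v)=\langle v,\iota\rangle$, so that $m_0(e)=0$ and $m_1(e)=r\iota/4$. The modulus of \eqref{eq:rep} is then $(r/4)^{|S|}$ times the left-hand side of the claim.

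In the integral in \eqref{eq:rep}, substitute $v^\phi$ for $v$ and average over $\phi$. By the invariance of $\Theta$ and of Haar measure, the integral becomes
\[
\int\Theta(v)\,\mathcal Z(v)\;\sE_v\prod_{e\in S}\langle\phi_bv_e\phi_w^{-1},\iota\rangle\dd v,\qquad \mathcal Z(v)=\int\prod_{e\notin S}p_e(v_e^\phi)\dd\phi>0 .
\]
In the same way, $\int\Theta\mathcal Z\dd v$ is the integral in \eqref{eq:rep} with $p_e=1$ for $e\in S$. For this choice $m_0(e)=1$ and $m_1(e)=0$ on $S$, so $\int\Theta\mathcal Z\dd v$ is at most the sum in parentheses. The claim follows from $\Theta\geq0$ and $r>1$.
\end{proof}

\section{Frustrated spin systems}\label{s:spin}

We have no useful information on the couplings in Corollary \ref{c:rep}, other than their size. In this section we therefore fix $\beta<\infty$ and consider spins $\phi_x\in\bbS$ on $\Z^2$ with weight $e^{H}$, where
\[
H(\phi)=\sum_{\{x,y\}:\,x\sim y}\langle\phi_xJ_{xy},\phi_y\rangle,\qquad J_{xy}=\bar J_{yx}\in\mathbb H,\qquad |J_{xy}|\leq\beta,
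\]
and the couplings are otherwise arbitrary. We have $H(g\phi)=H(\phi)$ for every constant $g\in\bbS$. If $A$ is a square or a square annulus, we write $\sE_A^\omega$ for the Gibbs expectation in $A$ with spins $\omega$ fixed on the boundary $\partial A\subset A$, and $F_A(\omega)$ for the logarithm of its partition function. A function $\Psi$ is called \emph{centred} if $\int\Psi(g\phi)\dd g=0$ for all $\phi$.

\begin{proposition}\label{p:spin}
For all $\beta,p>0$ there is $C=C(\beta,p)$ such that, for all $n\geq1$, all couplings, all boundary conditions $\omega$, and every centred function $\Psi$ of the spins in $\Lambda_1$ with $|\Psi|\leq1$,
\[
|\sE^\omega_{\Lambda_n}\Psi|\leq Cn^{-p}.
\]
\end{proposition}

We begin with the usual estimate on the cost of a spin wave; compare \cite{Pfister}. For a real function $f$ and an imaginary quaternion $\tau$, the configuration $e^{f\tau}\phi$ has the spin $e^{f(x)\tau}\phi_x$ at $x$.

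\begin{lemma}\label{l:wave}
Let $f$ vanish on $\partial A$, let $|\tau|=1$, and put $I=\beta\sum_{\{x,y\}}(f(x)-f(y))^2$, the sum being over the edges of $A$. Then, for $\Psi\geq0$,
\[
\sE_A^\omega\big[\Psi(e^{f\tau}\phi)\big]\leq e^{3I}\,\sE_A^\omega\big[\Psi^{4/3}\big]^{3/4}.
\]
\end{lemma}

\begin{proof}
Let $\psi(s)=H(e^{sf\tau}\phi)-H(\phi)$. Then $|\psi''|\leq I$, and $\sE_A^\omega e^{\psi(s)}=1$ for all $s$ by invariance of Haar measure. Taylor's formula gives $4\psi(-1)\leq\psi(-4)+10I$, whence $\sE_A^\omega e^{4\psi(-1)}\leq e^{10I}$. The left-hand side of the claim equals $\sE_A^\omega[\Psi e^{\psi(-1)}]$, and we apply H\"older's inequality.
\end{proof}

Next we define the stiffness. Put
\[
X_f^\tau F(\phi)=\frac{\mathrm d}{\mathrm ds}F(e^{sf\tau}\phi)\Big|_{s=0},\qquad \Delta_f=\sum_{\tau\in\{\qi,\qj,\qk\}}(X_f^\tau)^2 .
\]
The operator $X_f^\tau$ is linear in $f$ and in $\tau$. An $\ell$-square is a set $Q=x_Q+\{0,\dots,\ell\}^2$. Since $F_Q(g\phi)=F_Q(\phi)$, the functions $X_f^\tau F_Q$ and $\Delta_fF_Q$ do not change when a constant is added to $f$, and
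\begin{equation}\label{eq:equiv}
(X_f^\tau F_Q)(g\phi)=(X_f^{g^{-1}\tau g}F_Q)(\phi).
\end{equation}
By compactness, the derivatives of $F_Q$ of any given order are bounded in terms of $\ell$ and $\beta$ alone. We write $O_\ell(\cdot)$ for error terms whose constants depend only on these two numbers.

Suppose that $A$ is tiled by $\ell$-squares. We assign each edge to one square containing it, and set its coupling to zero in any other. Then $e^{F_A}$ is the integral of $\exp(\sum_QF_Q)$ over the spins on the sides of the squares that are not in $\partial A$. Rotate all spins by $e^{sf\tau}$, use the invariance of Haar measure, and differentiate twice. This gives, for every $f$,
\begin{equation}\label{eq:tile}
\Delta_fF_A=\sum_Q\sE_A^\omega[\Delta_fF_Q]+\sum_{\tau\in\{\qi,\qj,\qk\}}\Var_A^\omega\Big(\sum_QX_f^\tau F_Q\Big).
\end{equation}
The stiffness at scale $\ell$ is the finite number
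\[
\kappa_\ell=\sup\big(-\ell^{-2}\Delta_\lambda F_Q(\omega)\big),
\]
where $Q$ is an $\ell$-square and the supremum is over all couplings, all $\omega$, and all functions $\lambda(x)=u\cdot x$ with $u$ a unit vector of $\R^2$.

\begin{lemma}\label{l:stiff}
We have $\inf_\ell\kappa_\ell\leq0$.
\end{lemma}

\begin{proof}
Let $L=N\ell$, and tile $A=\{0,\dots,L\}^2$ by $N^2$ squares of side $\ell$. Fix couplings, a boundary condition and $\lambda(x)=u\cdot x$, and abbreviate $\sE=\sE_A^\omega$. Put
\[
k_A=-L^{-2}\Delta_\lambda F_A,\quad k_Q=-\ell^{-2}\Delta_\lambda F_Q,\quad j^\tau=\frac1L\sum_QX_\lambda^\tau F_Q,\quad \mathcal V=\sum_{\tau\in\{\qi,\qj,\qk\}}\Var(j^\tau).
\]
Then $k_Q\leq\kappa_\ell$ pointwise, and \eqref{eq:tile} reads
\begin{equation}\label{eq:step}
k_A=N^{-2}\sum_Q\sE k_Q-\mathcal V .
\end{equation}
Fix a smooth function $\varphi:[0,1]^2\to[0,\frac12]$, not identically zero, with compact support in the open square. We claim that
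\begin{equation}\label{eq:key}
\Big|N^{-2}\sum_Q\varphi(x_Q/L)\,\sE k_Q\Big|\leq C_1\sqrt{\mathcal V}+O_\ell(1/L),
\end{equation}
where $C_1$ depends on $\beta$ but \emph{not} on $\ell$.

To prove this, fix a smooth function $\varphi_1$ with compact support in $(0,1)^2$ that equals $1$ near the support of $\varphi$. For $y\in[0,1]^2$ set
\[
f_1(y)=\varphi_1(y)\,u\cdot y,\qquad f_2(y)=-\tfrac12\arcsin\varphi(y),\qquad R(y)=e^{f_2(y)\qj}e^{f_1(y)\qi}.
\]
For $\nu=1,2$ we compute $(\partial_\nu R)R^{-1}=\partial_\nu f_2\,\qj+\partial_\nu f_1\,\big(\cos(2f_2)\qi-\sin(2f_2)\qk\big)$, so that
\begin{equation}\label{eq:berry}
\langle(\partial_\nu R)R^{-1},\qk\rangle=\varphi\,u_\nu .
\end{equation}
The vector field $\varphi u$ is not a gradient. This is where the non-commutativity of $\bbS$ enters.

For $g\in\bbS$, let $T_g\phi$ be the configuration with spins $gR(x/L)g^{-1}\phi_x$, and let $\tau_g=g\qk g^{-1}$. The map $T_g$ is a composition of two spin waves as in Lemma \ref{l:wave}, each with $I\leq I_0$ for a constant $I_0=I_0(\beta)$. Two applications of that lemma, together with $(4/3)^2\leq2$, give $\sE|\Psi\circ T_g|\leq e^{6I_0}\sE[\Psi^2]^{1/2}$ for any $\Psi$. Take $\Psi=j^{\tau_g}-\sE j^{\tau_g}$, which satisfies $\sE[\Psi^2]\leq\mathcal V$. Since $j^\tau$ is linear in $\tau$, we have $\int\sE j^{\tau_g}\dd g=0$. Hence
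\begin{equation}\label{eq:upper}
\Big|\sE\int j^{\tau_g}(T_g\phi)\dd g\Big|\leq e^{6I_0}\sqrt{\mathcal V}.
\end{equation}

We now evaluate the integral in \eqref{eq:upper} for fixed $\phi$. For a square $Q$, put
\[
R_Q=R(x_Q/L),\qquad \eta_\nu=R_Q^{-1}\partial_\nu R(x_Q/L),\qquad \tau_Q=R_Q^{-1}\qk R_Q,\qquad \lambda_\nu(x)=(x-x_Q)_\nu .
\]
On $Q$ we have $R(x/L)=R_Q\exp\big(L^{-1}\sum_\nu\lambda_\nu(x)\eta_\nu+O_\ell(L^{-2})\big)$. We remove the constant rotation $gR_Qg^{-1}$ by \eqref{eq:equiv} and expand to first order:
\[
(X_\lambda^{\tau_g}F_Q)(T_g\phi)=X_\lambda^{g\tau_Qg^{-1}}F_Q(\phi)+\frac1L\sum_\nu X_{\lambda_\nu}^{g\eta_\nu g^{-1}}X_\lambda^{g\tau_Qg^{-1}}F_Q(\phi)+O_\ell(L^{-2}).
\]
The first term has mean zero in $g$. For the second, note that conjugation by a uniform $g$ is a uniform rotation of the imaginary quaternions. Any bilinear form $\mathcal B$ on them thus satisfies
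\[
\int\mathcal B(g\eta g^{-1},g\tau g^{-1})\dd g=\tfrac13\langle\eta,\tau\rangle\big(\mathcal B(\qi,\qi)+\mathcal B(\qj,\qj)+\mathcal B(\qk,\qk)\big).
\]
By \eqref{eq:berry}, $\langle\eta_\nu,\tau_Q\rangle=\varphi(x_Q/L)u_\nu$. Moreover, $\sum_\nu u_\nu\lambda_\nu$ differs from $\lambda$ by a constant. The second term therefore has mean $(3L)^{-1}\varphi(x_Q/L)\Delta_\lambda F_Q$. Summing over the $N^2$ squares and dividing by $L$ gives
\[
\int j^{\tau_g}(T_g\phi)\dd g=-\frac1{3N^2}\sum_Q\varphi(x_Q/L)\,k_Q(\phi)+O_\ell(1/L).
\]
Together with \eqref{eq:upper}, this proves \eqref{eq:key}.

Suppose now that $\kappa=\inf_\ell\kappa_\ell>0$. Given $\delta>0$, fix $\ell$ with $\kappa_\ell\leq\kappa+\delta$. For each $N$, choose the couplings, $\omega$ and $u$ so that $k_A\geq\kappa-\delta$. By \eqref{eq:step},
\[
N^{-2}\sum_Q(\kappa_\ell-\sE k_Q)+\mathcal V=\kappa_\ell-k_A\leq2\delta,
\]
and all terms on the left are non-negative. Hence \eqref{eq:key} yields
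\[
\kappa_\ell\,N^{-2}\sum_Q\varphi(x_Q/L)\leq2\delta+C_1\sqrt{2\delta}+O_\ell(1/L).
\]
Letting $N\to\infty$ gives $\kappa\int\varphi\leq2\delta+C_1\sqrt{2\delta}$, which is false for small $\delta$.
\end{proof}

Small stiffness makes an annulus insensitive to rotations of its inner boundary.

\begin{lemma}\label{l:annulus}
For every $\delta\in(0,1)$ there are $\ell$ and $n_1$, depending only on $\beta$ and $\delta$, such that the following holds for all multiples $n\geq n_1$ of $\ell$. For all couplings, all $\omega$, and every centred function $\Psi$ of the spins in $\Lambda_n$,
\[
|\sE^\omega_{\Lambda_{2n}}\Psi|\leq\sqrt\delta\,\|\Psi\|_\infty .
\]
\end{lemma}

\begin{proof}
Let $A$ be the annulus with boundary $\partial\Lambda_n\cup\partial\Lambda_{2n}$. Write $H=H_{\rm in}+H_A$, where $H_{\rm in}$ contains the edges with both ends in $\Lambda_n$. For $\phi\in\bbS^{\Lambda_n}$ and $g\in\bbS$, let $Y_\phi(g)=\exp F_A(g\phi|_{\partial\Lambda_n},\omega)$.

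Fix a smooth function $\chi_0$ on $\R^2$ that equals $1$ on $[-1,1]^2$ and vanishes outside $(-2,2)^2$, and put $\chi(x)=\chi_0(x/n)$. Let $\Delta$ be the Laplacian of the unit sphere $\bbS$. Then $\Delta\log Y_\phi(g)$ equals $\Delta_\chi F_A$ at the boundary condition $(g\phi,\omega)$.

Tile $A$ by $12n^2/\ell^2$ squares of side $\ell$. On each of them, $\chi$ is within $O_\ell(n^{-2})$ of an affine function with gradient at most $\|\nabla\chi_0\|_\infty/n$. Since $\Delta_\chi F_Q$ is a quadratic form in $\chi$ that ignores constants,
\[
\Delta_\chi F_Q\geq-\max(\kappa_\ell,0)\,\ell^2n^{-2}\|\nabla\chi_0\|_\infty^2-O_\ell(n^{-3}).
\]
We insert this in \eqref{eq:tile} and drop the variances. Choosing first $\ell$ by Lemma \ref{l:stiff} and then $n_1$, we obtain $\Delta\log Y_\phi\geq-\delta$, and hence $\Delta Y_\phi\geq-\delta Y_\phi$.

Let $Y=Y_\phi/\int Y_\phi\dd g$. The spectral gap of $-\Delta$ on $\bbS$ is $3$, so
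\[
3\int(Y-1)^2\leq-\int Y\Delta Y\leq\delta\int Y^2=\delta+\delta\int(Y-1)^2 .
\]
Thus $\int|Y-1|\leq\sqrt\delta$. Finally, by the invariance of $H_{\rm in}$,
\[
\sE^\omega_{\Lambda_{2n}}\Psi=\frac{\int e^{H_{\rm in}(\phi)}\int\Psi(g\phi)Y_\phi(g)\dd g\dd\phi}{\int e^{H_{\rm in}(\phi)}\int Y_\phi(g)\dd g\dd\phi}.
\]
Since $\Psi$ is centred, the inner integral in the numerator has modulus at most $\sqrt\delta\,\|\Psi\|_\infty\int Y_\phi\dd g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:spin}]
Apply Lemma \ref{l:annulus} with $\sqrt\delta=2^{-p}$, and take $n_1$ to be a multiple of $\ell$. Let $\Psi_k(\omega)=\sE^\omega_{\Lambda_{2^kn_1}}\Psi$. By invariance of $H$, each $\Psi_k$ is again centred. By the Gibbs property, $\Psi_{k+1}(\omega)$ is the expectation of $\Psi_k$ in $\Lambda_{2^{k+1}n_1}$. The lemma gives $\|\Psi_k\|_\infty\leq2^{-pk}$. For $n\geq n_1$ we use the largest $k$ with $2^kn_1\leq n$, and for $n<n_1$ the trivial bound.
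\end{proof}

Proposition \ref{p:spin} applies to spin systems on any finite subgraph of $\Z^2$: missing edges are given the coupling zero, and missing vertices carry independent uniform spins.

\section{Proof of Theorem \ref{t:cycles}}\label{s:cycles}

We first reduce to $\theta=1$ by the colouring device of \cite{CM}. Mark each proper cycle independently with probability $1-1/\theta$, and let $\omega$ be the family of marked cycles. Displaying the dependence on $\theta$, we have
\begin{equation}\label{eq:colour}
Z_\theta(V)=\sum_\omega(\theta-1)^{\#\omega}Z_1(V\setminus\omega),
\end{equation}
and given $\omega$, the remaining cycles follow the model with $\theta=1$ on $V\setminus\omega$. For $\ell\geq2$, the probability that $|\gamma_z|>\ell$ is $\theta$ times the probability that $|\gamma_z|>\ell$ and $\gamma_z$ is unmarked. A bound for $\theta=1$ that is uniform in the subgraph therefore suffices. We let $\theta=1$ for the rest of this section.

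For $S\subset E$, let $\mathcal E_S$ be the event that every edge of $S$ lies on a proper cycle and every proper cycle contains an even number of edges of $S$. Planarity lets us write its probability in the form required by Corollary \ref{c:rep}.

\begin{lemma}\label{l:signs}
For every $S\subset E$ there is $s\in\{\pm1\}^E$ such that $\bbP_V(\mathcal E_S)=\bbE_V\big[\prod_{e\in S}\sigma_e\prod_{e\in E}s_e^{\sigma_e}\big]$.
\end{lemma}

\begin{proof}
For $e\in S$, let $y_e$ be the centre of the unit square to the left of $e$, when $e$ is traversed from black to white. Draw a vertical half-line upwards from each $y_e$. Let $s_{e'}=-1$ exactly when the edge $e'$ is crossed by an odd number of these half-lines. Then $\prod_{e'\in\gamma}s_{e'}=(-1)^{\#\{e\in S:\ y_e\text{ inside }\gamma\}}$ for each proper cycle $\gamma$.

The random variable in the claim vanishes unless all edges of $S$ lie on proper cycles, so assume that they do. Let $o(\gamma)=1$ if $\gamma$ is oriented clockwise, and $o(\gamma)=-1$ otherwise. If $e\in S$ lies on $\gamma$, then $\sigma_e(-1)^{\one\{y_e\text{ inside }\gamma\}}=o(\gamma)$. If $e$ lies on another cycle $\gamma'$, then $y_e$ is inside $\gamma$ exactly when $\gamma'$ is. Writing $n(\gamma)$ for the number of edges of $S$ on $\gamma$, the random variable is therefore
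\[
\prod_\gamma\Big(o(\gamma)^{n(\gamma)}\prod_{\gamma'\text{ strictly inside }\gamma}(-1)^{n(\gamma')}\Big).
\]
Given the unoriented cycles, the orientations are independent and uniform. The conditional mean is thus $1$ if all $n(\gamma)$ are even, and $0$ otherwise.
\end{proof}

Let $n\geq2$. Call $S$ \emph{separated} if the black endpoints of its edges are at mutual $\ell^\infty$-distance greater than $2n$. For such $S$, apply Lemma \ref{l:signs} and Corollary \ref{c:rep} with $\iota=\qi$, noting that $\qi^{\sigma}=\qi\sigma$ for $\sigma=\pm1$. This gives
\[
\bbP_V(\mathcal E_S)\leq4^{|S|}\sup_v\Big|\sE_v\prod_{e\in S}\langle\phi_bv_e\phi_w^{-1},\qi\rangle\Big| .
\]
Each factor is centred, because the average of $g\xi g^{-1}$ over $g$ is real for every $\xi\in\mathbb H$. The boxes $b+\Lambda_n$ around the black endpoints are disjoint. Given the spins outside their interiors, the factors are independent. Proposition \ref{p:spin} with $p=5$ now yields
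\begin{equation}\label{eq:peierls}
\bbP_V(\mathcal E_S)\leq(Cn^{-5})^{|S|}.
\end{equation}

Let $k\geq2$ be even, and suppose that $|\gamma_z|\geq2(4n+1)^2k$. Choose a maximal separated set $S'$ of edges of $\gamma_z$ containing an edge at $z$. By maximality, every black vertex of $\gamma_z$ is within distance $2n$ of the black endpoint of an edge of $S'$. It follows that $|S'|\geq k$. It also follows that $S'$ is connected, if we call two edges adjacent when their black endpoints are within distance $4n+2$. Hence $S'$ has a connected subset $S$ of exactly $k$ edges that contains the edge at $z$, and $\mathcal E_S$ occurs.

This adjacency relation has degree at most $d_n=4(8n+5)^2$, so there are at most $4d_n^{2k}$ possible sets $S$. By \eqref{eq:peierls},
\[
\bbP_V\big(|\gamma_z|\geq2(4n+1)^2k\big)\leq4\,(Cd_n^2n^{-5})^k .
\]
Fixing $n$ so that $Cd_n^2n^{-5}\leq\frac12$ completes the proof. \qed

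\section{Proof of Theorem \ref{t:walk}}\label{s:walk}

Throughout this section $\rho>0$, and until the last step $\theta=1$. Corollary \ref{c:rep} controls the two-point function when its endpoints can be joined by an additional edge without violating planarity. We start with this case, and then reduce general paths to it.

\begin{lemma}\label{l:strip}
Let $(V,E)$ be a finite subgraph of $\Z^2$ contained in a vertical strip. Let $a\in V$ lie on one of the two bounding lines and $z\in V$ on the other; the lines may coincide. Then $Z^{a\to z}(V)\leq C(1+|a-z|)^{-3}Z(V)$.
\end{lemma}

\begin{proof}
Attach horizontal paths leaving the strip in opposite directions, with one edge at $a$ and one or two edges at $z$, so that their free ends $a',z'$ have opposite colours. Call the new vertex set $V'$. Then $Z^{a'\to z'}(V')=Z^{a\to z}(V)$. Since $Z(U)\geq\rho Z(U\setminus\{x\})$ for all $x\in U$, adding a leaf multiplies the partition function by at most $\rho+t/\rho$. Hence $Z(V')\leq CZ(V)$.

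Now join $a'$ and $z'$ by a new edge $e^*$ that passes above the graph. The result is simple, planar and bipartite, with degrees at most $4$. Apply Corollary \ref{c:rep} to it with $S=\{e^*\}$, $s\equiv1$ and $\iota=1$. The permutations with $\sigma_{e^*}\neq0$ have total weight $2Z^{a'\to z'}(V')$. Those with $\sigma_{e^*}=0$ have total weight
\[
Z(V')+tZ(V'\setminus\{a',z'\})\leq(1+t\rho^{-2})Z(V').
\]
The spin system does not involve $e^*$, and the observable is $\langle\phi_bv_{e^*},\phi_w\rangle$, where $\{b,w\}=\{a',z'\}$. Let $n=\|a'-z'\|_\infty-1\geq1$, and condition on the spins outside the interior of $b+\Lambda_n$. The observable becomes a centred function of $\phi_b$, and Proposition \ref{p:spin} with $p=3$ gives the claim.
\end{proof}

We need two identities for the weights $q$. If $\gamma$ consists of a path $\gamma'$, one further edge, and a path $\gamma''$, then
\begin{equation}\label{eq:mult}
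q_V(\gamma)=q_V(\gamma')\,q_{V\setminus\gamma'}(\gamma'').
\end{equation}
Next, let $\gamma\subset A\subset V$, and consider the random set $U=V\setminus\Orb(V\setminus A)\subset A$. Then
\begin{equation}\label{eq:restrict}
q_V(\gamma)=\bbE_V\big[\one\{\gamma\subset U\}\,q_U(\gamma)\big].
\end{equation}
To see this, let $\omega$ denote the family of cycles meeting $V\setminus A$. A given $\omega$ has probability $W(\omega)Z(V\setminus\omega)/Z(V)$, while $Z(V\setminus\gamma)$ is the sum of $W(\omega)Z((V\setminus\omega)\setminus\gamma)$ over those $\omega$ that avoid $\gamma$.

The \emph{span} of a path is the difference between the maximum and the minimum of its first coordinate. A path is a \emph{crossing} if one of its endpoints attains the minimum and the other the maximum. Let $b_h$ be the supremum, over finite subgraphs of $\Z^2$ and starting points, of the total $q$-weight of the crossings of span $h\geq0$. A crossing of span $h$ with a given starting point lies in one of at most two strips. Applying \eqref{eq:restrict} to such a strip, and then Lemma \ref{l:strip} to $U$, we obtain
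\begin{equation}\label{eq:bh}
b_h\leq C\sum_{j\in\Z}(1+h+|j|)^{-3}\leq C(1+h)^{-2}.
\end{equation}

\begin{lemma}\label{l:HW}
Let $c_n$ be the supremum, over finite subgraphs of $\Z^2$ and starting points, of the total $q$-weight of the paths with $n$ vertices. Then $c_n<\infty$ and $c_n\to0$.
\end{lemma}

\begin{proof}
Finiteness follows from $q_V(\gamma)\leq\rho^{-|\gamma|}$. For the limit we use the decomposition of Hammersley and Welsh \cite{HW}.

Consider first a path that starts at an extreme value of its first coordinate. Cut it just after its last visit to the opposite extreme. The first piece is a crossing. The remainder, if not empty, again starts at an extreme value of its own first coordinate, and it has strictly smaller span. By iteration, the path splits into crossings of strictly decreasing spans.

Now cut an arbitrary path $\gamma$ just after its last visit to the minimum of the first coordinate. The reversed first part and the second part are both of the type just considered. Thus $\gamma$ is a sequence of disjoint crossings joined by single edges, in which a block with strictly increasing spans is followed by a block with strictly decreasing spans. The largest of these spans is at least the span of $\gamma$ minus one.

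Fix the two sets of spans, and sum over the crossings from the last to the first, using \eqref{eq:mult}. There are at most four choices for each joining edge. The total weight of the paths from a given point with span greater than $h_0$ is therefore at most
\[
2\Big(\sum_{h\geq h_0}4b_h\Big)\prod_{h\geq0}(1+4b_h)^2 ,
\]
which tends to zero as $h_0\to\infty$ by \eqref{eq:bh}. The same holds for the second coordinate. A path with $n$ vertices has span at least $\sqrt n-1$ in one of the two coordinates, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:walk}]
Fix $n_0$ with $4c_{n_0}\leq\frac12$, and let $(V,E)\in\mathcal G_{n_0}$. Apply \eqref{eq:restrict} to the ball of radius $n_0$ around $a$. It shows that for $n\leq n_0$ the paths from $a$ with $n$ vertices have total weight at most $c_n$. The class $\mathcal G_{n_0}$ is closed under the deletion of vertices. Cutting a long path into pieces of $n_0$ vertices and using \eqref{eq:mult}, we obtain \eqref{eq:walk} for $\theta=1$.

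For $\theta>1$, apply \eqref{eq:colour} to both $V$ and $V\setminus\gamma$. This shows that $q_V(\gamma)$ is the mean, over the marked cycles $\omega$, of $\one\{\gamma\cap\omega=\emptyset\}$ times the weight $q_{V\setminus\omega}(\gamma)$ of the model with $\theta=1$. So \eqref{eq:walk} holds for all $\theta\geq1$.

A proper cycle $\gamma$ through $z$, read as a path from $z$, has probability $\theta q_V(\gamma)$. This gives the bound on cycle lengths. The first bound in \eqref{eq:twopoint} is immediate from \eqref{eq:walk}. For the second, decompose according to the cycle through a vertex $x$. Removing $x$ from a non-trivial cycle leaves a path in $V\setminus\{x\}$ that starts at a neighbour of $x$. By \eqref{eq:walk},
\begin{equation}\label{eq:ratio}
Z(V)\leq\big(\rho+4(t+\theta)C\big)Z(V\setminus\{x\}).
\end{equation}
A shortest path from $a$ to $z$ thus has weight at least $C^{-k-1}$. Dividing \eqref{eq:walk} by this lower bound for $Z^{a\to z}(V)/Z(V)$ completes the proof.
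\end{proof}

\section{Proof of Theorem \ref{t:mixing}}\label{s:mixing}

Here $t=\theta=1$ and $\rho>0$. Consider the bipartite graph with vertices $x^+,x^-$ for $x\in V$, edges $x^+x^-$ of weight $\rho$, and edges $x^+y^-$ of weight $1$ for $x\sim y$. Its perfect matchings are the permutations in $\mathcal S_V$, with their weights. The matchings that miss exactly $z^+$ and $a^-$ have total weight $Z^{a\to z}(V)$. We compare different domains by switching along alternating paths, in the spirit of \cite{vdB,KRS}.

\begin{proof}[Proof of (i) and (ii)]
By the triangle inequality it suffices to prove (i) for $U=V\setminus\{y\}$. Let $D$ and $D'$ be independent matchings with laws $\bbP_V$ and $\bbP_U$. Their union consists of doubled edges, alternating cycles, and one alternating path $\Gamma$ from $y^+$ to $y^-$. Exchanging $D$ and $D'$ on all the cycles preserves the joint law, and the new $D$ agrees with the old $D'$ away from $\Gamma$. Hence $|\bbE_Vf-\bbE_Uf|$ is at most twice the probability that $\Gamma$ contains an edge $z^+a^-$ of $D'$ with $z\in B$ or $a\in B$.

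Fix such an edge. When $\Gamma$ is followed from $y^+$, the vertex $a^-$ comes before $z^+$. Delete the edge from $D'$, and exchange the two matchings on the part of $\Gamma$ from $y^+$ to $a^-$. The first matching now misses exactly $y^+$ and $a^-$, and the second misses exactly $z^+$ and $y^-$. This operation is injective, because the exchanged part is the component of $y^+$ in the new union. The probability that $\Gamma$ contains the given edge of $D'$ is therefore at most
\[
\max(1,\rho)\,\frac{Z^{a\to y}(V)\,Z^{y\to z}(V)}{Z(V)\,Z(U)}\leq Ce^{-c|z-y|},
\]
by \eqref{eq:twopoint} and \eqref{eq:ratio}. Summing over the edges proves (i).

For (ii), let $k=\dist(B,B')$, and condition on the cycles meeting $B'$; they determine $f'$. By Theorem \ref{t:cycles}, they stay within distance $k/2$ of $B'$ except with probability $C|B'|e^{-ck}$. When they do, the Markov property and (i) show that the conditional mean of $f$ is within $C|B|e^{-ck}$ of $\bbE_Vf$.
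\end{proof}

\begin{proof}[Proof of (iii)]
We adapt the idea of Dobrushin and Shlosman \cite{DS} that mixing in all domains excludes complex zeros. For $h\in\mathbb C$, let $\zeta(V)$ be the partition function with parameter $\rho+h$, divided by $Z(V)$. We will find $\eta\in(0,\frac12]$ and $\delta\in(0,1]$ such that for $|h|\leq\delta$, all finite $V\subset\Z^2$ and all $y\in V$,
\begin{equation}\label{eq:zero}
\zeta(V\setminus\{y\})\neq0,\qquad\Big|\frac{\zeta(V)}{\zeta(V\setminus\{y\})}-1\Big|\leq\eta .
\end{equation}
The functions $|\Lambda_n|^{-1}\log\zeta(\Lambda_n)$ are then holomorphic and uniformly bounded on $\{|h|<\delta\}$. They converge for real $h$, since $Z$ is supermultiplicative over disjoint sets. Vitali's theorem gives (iii).

We prove \eqref{eq:zero} by induction on $|V|$, and we may take $y=0$. Let $n$ be large, $T=V\cap\partial\Lambda_n$ and $O=V\setminus\Lambda_n$. Let $\omega$ be the family of cycles meeting $T$, and $|\omega|$ its number of vertices. The induction hypothesis applies to all subsets of $O$. Thus $\zeta(O)\neq0$, and $Y(\omega)=\zeta(O\setminus\omega)/\zeta(O)$ satisfies $|Y-1|\leq e^{2\eta|\omega|}-1$.

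Let $V'$ be either $V$ or $V\setminus\{0\}$. Once $\omega$ is removed, the remaining vertices inside and outside $\Lambda_n$ are disconnected from each other. Hence
\begin{equation}\label{eq:zeta}
\frac{\zeta(V')}{\zeta(O)}=\bbE_{V'}\big[(1+h/\rho)^{\#\{\text{fixed points in }\Lambda_n\}}\,Y\big]=\bbE_{V'}\big[(1+O_n(|h|))\,Y\big],
\end{equation}
where $O_n$ has a constant depending only on $n$ and $\rho$.

Reveal the cycles through the at most $8n$ vertices of $T$ one at a time. The Markov property and Theorem \ref{t:cycles} give $\bbE_{V'}e^{c_1|\omega|}\leq C^{n}$ for some $c_1>0$, and so $\bbE_{V'}e^{c_1|\omega|/n}\leq C$ by Jensen's inequality. If $\eta\leq c_1/(8n)$, it follows that
\begin{equation}\label{eq:L2}
\bbE_{V'}\big[|Y-1|^2\big]^{1/2}\leq C\eta n .
\end{equation}
The laws of $\omega$ under $\bbP_V$ and $\bbP_{V\setminus\{0\}}$ are at total variation distance at most $Ce^{-cn}$. Indeed, under either measure $\omega$ avoids $\Lambda_{\lfloor n/2\rfloor}$ except with probability $Ce^{-cn}$, and on this event we can use (i) with $B=V\setminus\Lambda_{\lfloor n/2\rfloor}$. By Cauchy--Schwarz and \eqref{eq:L2}, the two expectations of $Y-1$ differ by at most $C\eta ne^{-cn}$. Now \eqref{eq:zeta} gives
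\[
\Big|\frac{\zeta(V)-\zeta(V\setminus\{0\})}{\zeta(O)}\Big|\leq C\eta ne^{-cn}+C_n|h|,\qquad\Big|\frac{\zeta(V\setminus\{0\})}{\zeta(O)}-1\Big|\leq C\eta n+C_n|h|,
\]
with constants independent of $V$ and $\eta$. Choose $n$ with $Cne^{-cn}\leq\frac14$, then $\eta\leq\min(\frac12,\frac{c_1}{8n})$ with $C\eta n\leq\frac14$, and finally $\delta\leq1$ with $C_n\delta\leq\eta/4$. The two bounds are then at most $\eta/2$ and $\frac12$, which proves \eqref{eq:zero}.
\end{proof}

We close by recording the limits of the method. The lattice must be planar and bipartite for Proposition \ref{p:rep} to hold. Our results therefore say nothing about the triangular lattice, or about the Gaussian jumps simulated in \cite{Betz}, for which a Kosterlitz--Thouless phase remains plausible. The inequality $t+\rho^2/16>1$ is what makes $\beta$ finite, and it fails at the double-dimer point, as it must. Finally, Lemma \ref{l:stiff} is qualitative, so we obtain no explicit bound on the growth of the correlation length as $\alpha\to-\infty$.

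\end{document}
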